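\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb,url,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbV}{\mathbb{V}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\al}{\alpha}
\newcommand{\Gam}{\Gamma}
\newcommand{\Del}{\Delta}
\newcommand{\Lam}{\Lambda}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\bs}{\backslash}
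\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}

\title{Algebraic fundamental groups determine congruence ball quotients of simplest type up to conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Gam<\PU(n,1)$ and $\Del<\PU(m,1)$ be torsion-free cocompact congruence lattices of simplest type, with $n\ge 2$. This paper shows that their profinite completions are isomorphic if and only if the associated ball quotients are conjugate under $\Aut(\bbC)$. In particular, the finite quotients of such a lattice determine the dimension, volume, and Hodge numbers of its ball quotient. More generally, a compact K\"ahler manifold whose fundamental group has profinite completion $\wh\Gam$ admits a holomorphic map of rank at least two to a conjugate of $\Gam\bs\bbB^n$. This also gives a version of Siu's strong rigidity theorem for profinite homotopy types. The main step is to recover the tower of unitary Shimura varieties from the relations among cup products of classes of degree one.
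\end{abstract}

\section{Introduction}\label{sec:Intro}

Two smooth complex projective varieties $X$ and $Y$ are \emph{conjugate} if $X\cong Y^s$ for some $s\in\Aut(\bbC)$, where $Y^s$ is obtained by applying $s$ to equations for $Y$. Conjugate varieties have the same algebraic fundamental group, that is, there is an isomorphism
\begin{equation}\label{eq:Iso}
\wh{\pi_1(X)}\cong\wh{\pi_1(Y)}
\end{equation}
of profinite completions. Their topological fundamental groups can differ, even for locally symmetric varieties \cite{MilneSuh}. Stover used conjugation to construct nonisomorphic cocompact lattices in $\PU(n,1)$ with isomorphic profinite completions for every $n\ge2$ \cite{StoverProfinite}. The profinite rigidity problem for these lattices is therefore to decide whether conjugation is the only source of \eqref{eq:Iso} among the ball quotients $\Gam\bs\bbB^n$. This is an instance of the question, raised in \cite[Question 1.1]{HLPSV}, of how much of an aspherical projective variety is determined by its algebraic fundamental group.

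The corresponding problem is well understood for several other Lie groups. Lattices in $\mathrm{PSL}_2(\bbR)$ are distinguished from one another by their finite quotients \cite{BCR}. Following the first absolutely rigid examples \cite{BMRS}, recent preprints prove the same for lattices in $\mathrm{PSL}_2(\bbC)$ \cite{Xu,Hou}. In higher rank, the congruence subgroup property turns the problem into one about algebraic groups \cite{KK}. These arguments use either the topology of manifolds of low dimension or an explicit description of the completion, and neither is available for $\PU(n,1)$. The closest earlier result for compact ball quotients is Stover's theorem that \eqref{eq:Iso} implies conjugacy among the one hundred fake projective planes, whose proof compares explicit finite quotients by computer \cite{StoverFake}.

The first main result solves the problem in all dimensions for cocompact congruence lattices of simplest type. These are the lattices given by congruence subgroups of unitary groups of hermitian forms over CM fields; the definition is recalled in Section~\ref{sec:Proof}.

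\begin{thm}\label{thm:Main}
Let $\Gam<\PU(n,1)$ and $\Del<\PU(m,1)$ be torsion-free cocompact congruence lattices of simplest type, with $n\ge2$. Then $\wh\Gam\cong\wh\Del$ if and only if $\Gam\bs\bbB^n$ and $\Del\bs\bbB^m$ are conjugate varieties.
\end{thm}

\begin{cor}\label{cor:Main}
If $\Gam$ and $\Del$ are as in Theorem~\ref{thm:Main} and have the same finite quotients, then their ball quotients have the same dimension, Hodge numbers, Euler characteristic, and volume.
\end{cor}

\begin{proof}
Finitely generated groups with the same finite quotients have isomorphic profinite completions. Conjugation preserves dimension and Hodge numbers, hence the Euler characteristic, which determines the volume by the Chern--Gauss--Bonnet formula.
\end{proof}

Theorem~\ref{thm:Main} comes from a statement that produces holomorphic maps out of abstract isomorphisms of profinite groups. For maps to curves, results of this kind are due to van Dobben de Bruyn \cite{vDdB} and to Hughes, Llosa Isenrich, Py, Stover, and Vidussi \cite{HLPSV}.

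\begin{thm}\label{thm:Map}
Let $Y=\Gam\bs\bbB^n$ with $\Gam$ as in Theorem~\ref{thm:Main}, and let $X$ be a compact K\"ahler manifold with $\wh{\pi_1(X)}\cong\wh\Gam$. Then there are $s\in\Aut(\bbC)$ and a holomorphic map $f:X\to Y^s$ with $\dim f(X)\ge2$. The map $f^*$ is an isomorphism on $H^1(\,\cdot\,,\bbC)$, and if $n\ge3$ it is injective on $H^{1,1}(Y^s)$.
\end{thm}

Siu proved that a compact K\"ahler manifold homotopy equivalent to $Y$ is biholomorphic to $Y$ or to its complex conjugate \cite{Siu}. The last main result contains the analogue for profinite homotopy types in the sense of Artin and Mazur \cite{AM}.

\begin{thm}\label{thm:Kahler}
Let $X$ and $Y$ be as in Theorem~\ref{thm:Map}.
\begin{enumerate}
\item If $X$ and $Y$ have the same profinite homotopy type, then $X$ is biholomorphic to a conjugate of $Y$.
\item If $n=2$ and $\pi_1(X)$ is residually finite, then $f_*:\pi_1(X)\to\pi_1(Y^s)$ has finite kernel and image of finite index.
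\end{enumerate}
\end{thm}

\subsubsection*{Comments on the main results}

\begin{rem}
Theorem~\ref{thm:Main} fails for $n=1$, where the fundamental group sees only the genus. This paper does not settle its analogue for noncongruence lattices or lattices not of simplest type. Nor does it assert that every isomorphism $\wh\Gam\cong\wh\Del$ is itself induced by conjugation. No information about the congruence kernel or about goodness of $\Gam$ is used.
\end{rem}

\begin{rem}
For $n\ge3$ the map in Theorem~\ref{thm:Map} need not be surjective, since a smooth ample divisor in $Y$ has fundamental group $\Gam$.
\end{rem}

\begin{rem}
Theorem~\ref{thm:Main} can be read as an anabelian statement in which no Galois action is given. Wang \cite{Wang} recently proved a Hodge-theoretic anabelian theorem for ball quotients. Its input is a homomorphism between discrete fundamental groups, whereas here the existence of such a homomorphism is the main difficulty.
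\end{rem}

\subsubsection*{Comments on the proofs and organization of the paper}

The profinite completion determines the first cohomology of each finite cover, along with the relations among cup products of two such classes. Theorem~\ref{thm:Theta} says that the relations among the holomorphic one-forms built from theta functions cut out the tangent spaces to the conjugates of the congruence tower. This produces $f$. To see that $f$ is an isomorphism, one uses that classes of type $(1,1)$ are virtually sums of cup products \cite{BMM,StoverToledo}. The idea that this makes such classes visible in $\wh\Gam$ is due to Stover \cite{StoverCoh}.

Section~\ref{sec:Proof} deduces the main results from Theorem~\ref{thm:Theta}. Section~\ref{sec:Theta} constructs the one-forms, and Sections~\ref{sec:Gauss} and~\ref{sec:Pairs} solve the quadratic relations.

\section{Proofs of the main results}\label{sec:Proof}

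Let $E$ be a CM field with totally real subfield $F\ne\bbQ$, and let $E^1$ be its group of elements of norm one. Fix an embedding $\tau:E\to\bbC$ and a hermitian space $(V,h)$ over $E$ of dimension $n+1$ that has signature $(n,1)$ at $\tau$ and is positive definite at the other infinite places. Put $\bbV=V\otimes_\bbQ\bbA_f$. A \emph{cocompact congruence lattice of simplest type} is the image $\Gam$ in $\PU(n,1)$ of $\U(V)\cap K$, for a compact open subgroup $K<\U(\bbV)$. From now on $n\ge2$ and $\Gam$ is torsion-free.

A \emph{rational structure} is an $E$-subspace $V'\subset\bbV$ with $V'\otimes_\bbQ\bbA_f=\bbV$ on which $h$ takes values in $E$. For $\sig:E\to\bbC$, let $\bbS_\sig$ be the set of pairs $(V',\ell)$, where $V'$ is a rational structure that has signature $(n,1)$ at $\sig$ and is positive definite elsewhere, and $\ell\subset V'\otimes_\sig\bbC$ is a negative line. The pairs with a given $V'$ form a ball, called a \emph{leaf}. By the Hasse principle $\U(\bbV)$ permutes the leaves transitively, so $K\bs\bbS_\sig$ is the usual unitary Shimura variety, a finite union of compact ball quotients. Note that $\bbS_{\ol\sig}$ is $\bbS_\sig$ with the opposite complex structure.

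Let $B\subset\bbS_\tau$ be the leaf of $V$, so $Y=\Gam\bs B$ is a component of $K\bs\bbS_\tau$. For an open normal subgroup $K'$ of $K$, let $Y_{K'}$ be the image of $B$ in $K'\bs\bbS_\tau$. There is a natural homomorphism
\[
r:\wh\Gam\longrightarrow\ol K=K/(K\cap E^1).
\]
By strong approximation its image $\ol\Gam$ is the image of $\{k\in K:\det k\in E^1\}$, which does not depend on the leaf. For any leaf $B'$, let $\Omega(B')$ be the space of holomorphic one-forms on $B'$ invariant under some congruence subgroup. The following facts are known.

\begin{thm}\label{thm:Known}
\begin{enumerate}
\item Every component of every $K\bs\bbS_\sig$ is isomorphic to $Y^s$ for some $s\in\Aut(\bbC)$, in such a way that the isomorphism of algebraic fundamental groups respects the maps to $\ol K$ up to conjugation in $\ol K$.
\item If $n\ge3$, every class in $H^{1,1}(Y)$ pulls back on some $Y_{K'}$ to a sum of cup products of classes of degree one.
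\end{enumerate}
\end{thm}

Indeed, the towers $(K\bs\bbS_\sig)_K$ are the complex fibers of a single tower of $E$-schemes with an action of $\U(\bbV)$; see \cite[\S10]{Gross} and \cite[Prop.~C.5]{Liu}. By the reciprocity law \cite{Deligne} and Hilbert's Theorem~90, $\Aut(\bbC/E)$ is transitive on geometric components, which gives Part~1. For Part~2, $H^{1,1}$ is spanned by totally geodesic divisors when $n\ge3$ \cite{BMM}, and their classes are virtually sums of cup products \cite[Thms.~3.3 and~3.4]{StoverToledo}. For $n\ge4$ this is also a case of \cite[Thm.~3.3]{StoverCoh}.

Let $Z$ be a complex vector space of finite dimension. A linear map $\beta:\Omega(B)\to Z^*$ \emph{preserves relations} if
\[
\sum\omega_i\wedge\omega_i'=0\text{ on }B\quad\Longrightarrow\quad\sum\beta(\omega_i)\wedge\beta(\omega_i')=0\text{ in }\bigwedge\nolimits^2Z^*.
\]
Everything needed about theta functions is collected in the next statement, which is proved in Sections~\ref{sec:Theta}--\ref{sec:Pairs}.

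\begin{thm}\label{thm:Theta}
Let $\delta\in E$ satisfy $\tau(\delta)\in i\bbR_{>0}$. Put $\Phi=\{\sig:\sig(\delta)\in i\bbR_{>0}\}$ and $\bbS_\Phi=\bigsqcup_{\sig\in\Phi}\bbS_\sig$. There are a smooth projective representation $\calH$ of $\U(\bbV)$ and, for each leaf $B'\subset\bbS_\Phi$, a projectively $\ol\Gam$-equivariant linear map $\calH\to\Omega(B')$, $\ph\mapsto\al_\ph$, with the following properties. For $y\in B'$, let $T_y\subset\calH^*$ consist of the functionals $\ph\mapsto\al_\ph(v)$ with $v$ tangent to $B'$ at $y$.
\begin{enumerate}
\item At each point the $\al_\ph$ realize all $1$-jets of closed holomorphic one-forms. One has $T_{gy}=gT_y$ for $g\in\U(\bbV)$, and $T_y\cap T_{y'}=0$ for distinct $y,y'\in\bbS_\Phi$.
\item As $\delta$ and $\ph$ vary, the forms $\al_\ph$ on $B$ span $\Omega(B)$.
\item Suppose $\beta:\Omega(B)\to Z^*$ preserves relations, and let $T(\beta)\subset\calH^*$ consist of the functionals $\ph\mapsto\beta(\al_\ph)(v)$ with $v\in Z$. If $\dim T(\beta)\ge2$, then $T(\beta)\subseteq T_y$ for some $y\in\bbS_\Phi$.
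\end{enumerate}
\end{thm}

Two lemmas pass from this pointwise statement to holomorphic maps.

\begin{lem}\label{lem:Family}
Let $\mathcal E$ be a holomorphic vector bundle on a simply connected complex manifold $M$, and let $\beta:\Omega(B)\to H^0(M,\mathcal E^*)$ be linear. Suppose that each evaluation $\beta_x$ preserves relations and that $\dim T(\beta_x)\ge2$ for some $x$. Then there is a unique holomorphic map $\wt f$ from $M$ to a leaf of $\bbS_\Phi$ with $T(\beta_x)\subseteq T_{\wt f(x)}$ for all $x$.
\end{lem}

\begin{proof}
Choose $K'$ acting freely on $\bbS_\Phi$, so $N=K'\bs\bbS_\Phi$ is a compact complex manifold. The space $\calH$ is an increasing union of $K'$-stable subspaces $\calH'$ of finite dimension, on each of which $K'$ acts projectively through a finite group. For each $\calH'$, the condition
\[
\dim\big(T(\beta_x)+T_{ky}\big)\big|_{\calH'}\le n\quad\text{for some }k\in K'
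\]
defines an analytic subset of $M\times N$. Since $K'$ is compact and $\dim T_y=n$, the intersection of these subsets consists of the $(x,K'y)$ with $T(\beta_x)\subseteq T_{ky}$ for some $k$. By Theorem~\ref{thm:Theta}, it is a graph over the Zariski open set where $\dim T(\beta_x)\ge2$. It thus defines a meromorphic map from $M$ to $N$, which is holomorphic because $N$ has no rational curves. Lift it to a map $\wt f$ into a leaf.

For fixed $\calH'$, the displayed inequalities with $y=\wt f(x)$ define finitely many analytic sets covering $M$, so one $k$ works for all $x$. By compactness one $k$ works for all $\calH'$, and $k\wt f$ is the required map. It is unique by Part~1 of Theorem~\ref{thm:Theta}.
\end{proof}

\begin{lem}\label{lem:Closed}
Let $\wt f$ be a holomorphic map from a connected manifold $M$ to a leaf, and let $\ph\mapsto\omega_\ph$ be a linear map from $\calH$ to closed holomorphic one-forms on $M$. Suppose that for each $x$ the functionals $\ph\mapsto\omega_\ph(v)$, with $v$ tangent at $x$, lie in $T_{\wt f(x)}$. If one of the families $(\omega_\ph)$ and $(\wt f^*\al_\ph)$ has rank at least two at some point, then the other is a constant multiple of it.
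\end{lem}

\begin{proof}
Write $\al_\ph=\sum a_j\,dz_j$. By hypothesis $\omega_\ph=\sum(a_j\circ\wt f)\,b_j$ for holomorphic one-forms $b_j$ independent of $\ph$. At any point, the values $a_j$ and the symmetric matrix $(\partial a_j/\partial z_k)$ are arbitrary. Thus $d\omega_\ph=0$ gives $db_j=0$ and $(\xi\cdot d\wt f)\wedge(\xi\cdot b)=0$ for all $\xi\in\bbC^n$. If two linear maps take proportional values on every vector and one has rank at least two, then the other is a scalar multiple of it. On an open set this gives a holomorphic factor of proportionality. It is constant because both families are closed and the rank is at least two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Map}]
Put $\Del=\pi_1(X)$ and fix an isomorphism $\Theta:\wh\Del\to\wh\Gam$. Let $X_{K'}$ be the cover corresponding to $Y_{K'}$, and let $\wt X$ be the universal cover. Fix a prime $p$ and an embedding $\bbQ_p\to\bbC$. Then $\Theta$ induces compatible equivariant isomorphisms
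\[
\Theta^*:H^1(Y_{K'},\bbC)\longrightarrow H^1(X_{K'},\bbC).
\]
For any compact manifold $M$, the map $H^2(\wh{\pi_1(M)},\bbZ/p^k)\to H^2(M,\bbZ/p^k)$ is injective \cite[\S I.2.6]{Serre}. Hence $\Theta^*$ identifies the kernels of the two cup product maps $\bigwedge^2H^1\to H^2$.

\smallskip
\emph{Step 1: comparing Hodge decompositions.} For $\omega\in\Omega(B)$, let $\beta^+(\omega)$ and $\beta^-(\omega)$ be the holomorphic and antiholomorphic forms on $\wt X$ whose sum represents $\Theta^*\omega$. Let $P^\pm\omega\in\Omega(B)$ be the $(1,0)$-part of $(\Theta^*)^{-1}\beta^\pm(\omega)$, so $P^++P^-=1$. Cup products respect Hodge types, and a holomorphic form on a compact K\"ahler manifold vanishes if its class does. Therefore $\beta^+$, $\beta^-$, and all the maps $tP^++P^-$ with $t\in\bbC$ preserve relations at every point.

Fix $\delta$ and $y\in B$, and apply Lemma~\ref{lem:Family} with $M=\bbC$ to the evaluation of $tP^++P^-$ at $y$. The resulting map from $\bbC$ to a ball is constant, and its value at $t=1$ is $y$. Lemma~\ref{lem:Closed}, applied to the identity map of $B$, now gives constants $\lam^\pm$ with
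\[
P^\pm\al_\ph=\lam^\pm\al_\ph\quad(\ph\in\calH),\qquad\lam^++\lam^-=1.
\]

\smallskip
\emph{Step 2: constructing the map.} Choose a sign with $\lam^\pm\ne0$, and choose $\ph_1,\ph_2$ with $\al_{\ph_1}\wedge\al_{\ph_2}\ne0$. The product of the two classes $(\Theta^*)^{-1}\beta^\pm(\al_{\ph_i})$ has nonzero $(2,0)$-part, so $\beta^\pm(\al_{\ph_1})\wedge\beta^\pm(\al_{\ph_2})\ne0$. Lemma~\ref{lem:Family} gives a map $\wt f$ from $\wt X$ to a leaf $B'\subset\bbS_\sig$ with $\sig\in\Phi$, holomorphic or antiholomorphic according to the sign. By uniqueness it is equivariant for $r\Theta:\Del\to\ol K$. It is not constant, since $r\Theta(\Del)$ is infinite and point stabilizers in $\ol K$ are finite. By Lemma~\ref{lem:Closed}, there is a constant $c\ne0$ with
\begin{equation}\label{eq:Pullback}
\beta^\pm(\al_\ph)=c\,\wt f^*\al_\ph\quad(\ph\in\calH),
\end{equation}
where $\al_\ph$ is taken on $B$ on the left and on $B'$ on the right. After replacing $\sig$ by $\ol\sig$ if necessary, $\wt f$ descends to a holomorphic map $f:X\to Y^s$ of rank at least two.

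\smallskip
\emph{Step 3: the map on cohomology.} By Part~1 of Theorem~\ref{thm:Known}, one may replace $Y$ by $Y^s$. Thus assume that there is an equivariant holomorphic map $\wt f$ of rank at least two to a leaf $B'\subset\bbS_\tau$, with rational structure $V'$. Let $\delta$ be arbitrary, take any sign with $\lam^\pm\ne0$, and let $\wt f_1$ be the map from Step~2, with rational structure $V_1$.

The preimage of $r\Theta(\Del)$ in $K$ preserves $V'$ and $V_1$, and its closure contains an open subgroup of $\SU(\bbV)$. Its $E$-span is therefore both $\End_E(V')$ and $\End_E(V_1)$, so $V_1=uV'$ for a finite idele $u$ of $E$. Then $u:V'\to V_1$ is a similitude. It follows that $\wt f_1$ also takes values in $\bbS_\tau$ and that $u$ identifies the two leaves holomorphically and equivariantly. Homotopic harmonic maps of rank at least two to a compact negatively curved manifold coincide \cite{Hartman}, so $\wt f_1=u\wt f$. In particular $\wt f_1$ is holomorphic. Hence, for every $\delta$, one has $\lam^-=0$, $\lam^+=1$, and $\beta^+(\al_\ph)\in\wt f^*\Omega(B')$.

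By Part~2 of Theorem~\ref{thm:Theta}, the $\ol\Gam$-equivariant map $\Omega(B')\to\Omega(B)$ taking $\omega$ to the $(1,0)$-part of $(\Theta^*)^{-1}\wt f^*\omega$ is surjective. Let $Y'_{K'}$ be the image of $B'$ in $K'\bs\bbS_\tau$. Averaging gives a surjection $H^{1,0}(Y'_{K'})\to H^{1,0}(Y_{K'})$ that factors through $f^*$. The three manifolds $X_{K'}$, $Y_{K'}$, and $Y'_{K'}$ have fundamental groups with isomorphic completions, hence equal first Betti numbers. Thus
\[
f^*:H^1(Y'_{K'},\bbC)\longrightarrow H^1(X_{K'},\bbC)
\]
is an isomorphism. It follows that $f^*$ maps the image of $\bigwedge^2H^1(Y'_{K'})$ in $H^2(Y'_{K'})$ onto the corresponding image for $X_{K'}$. These images have equal dimension, so $f^*$ is injective on the first. Part~2 of Theorem~\ref{thm:Known} finishes the proof.
\end{proof}

The next lemma is known; see \cite{CReid}. A short proof is included.

\begin{lem}\label{lem:Endo}
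An endomorphism $e$ with open image of a finitely generated profinite group $G$ has finite kernel.
\end{lem}

\begin{proof}
The indices $[e^kG:e^{k+1}G]$ are nonincreasing. After replacing $G$ by the open subgroup $e^kG$ for large $k$, they are constant, and it suffices to show that $e$ is injective. Now $[G:e^jG]=[eG:e^{j+1}G]=[G:e^jG\cdot\ker e]$, so $\ker e$ lies in $G_\infty=\bigcap e^jG$. By compactness $eG_\infty=G_\infty$. The intersection $G_d$ of the open subgroups of index at most $d$ is open and $e$-stable, so $e$ is bijective on the finite group $G_\infty/(G_\infty\cap G_d)$. Thus $\ker e\subseteq\bigcap G_d=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Kahler}]
If $n=2$, then $f$ is surjective, so the image of $f_*$ has finite index. Part~2 follows by applying Lemma~\ref{lem:Endo} to $\wh{\pi_1(X)}\to\wh{\pi_1(Y^s)}\cong\wh{\pi_1(X)}$.

For Part~1, let $\Theta$ come from a profinite homotopy equivalence. Then $\Theta^*$ extends to isomorphisms between the cohomology rings of corresponding finite covers. In particular $\dim X=n$. Step~2 above now applies to a product of $n$ forms, so $f$ has rank $n$ by \eqref{eq:Pullback}. Thus $f^*$ is injective on cohomology, and it is bijective since the Betti numbers agree. A K\"ahler class on $X$ is then a pullback, so $f$ is finite. Write $f_*\bbC[n]=\bbC[n]\oplus\mathcal P$. The sheaf $\mathcal P$ is perverse with Euler characteristic zero. On a projective manifold with ample cotangent bundle, such as $Y^s$, every nonzero perverse sheaf has positive Euler characteristic, by Kashiwara's index theorem and the positivity theorem of Fulton and Lazarsfeld; see \cite{LMW}. So $\mathcal P=0$, and $f$ is finite of degree one, hence an isomorphism.
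\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Suppose $\wh\Gam\cong\wh\Del$, and put $X=\Del\bs\bbB^m$. Theorem~\ref{thm:Map} gives $f:X\to Y^s$, so $m\ge2$, and then also $f':Y\to X^{s'}$. If one of $m,n$ is $2$, then Part~2 of Theorem~\ref{thm:Kahler} and cohomological dimension show that both are, and $f,f'$ are surjective.

Otherwise, consider the composition $f^{s'}\circ f'$ from $Y$ to a conjugate of $Y$. Conjugation preserves injectivity on $H^{1,1}=H^1(\Omega^1)$, so this map is injective, hence bijective, on $H^{1,1}$. A K\"ahler class on $Y$ is therefore a pullback, and $f'$ is finite. By symmetry $f$ is finite. So again $m=n$ and both maps are surjective.

Let $R$ be the ramification divisor of $f$. The canonical classes are ample, so
\[
K_X^n\ \ge\ \deg(f)\,K_Y^n+K_X^{n-1}\cdot R.
\]
Similarly $K_Y^n\ge K_X^n$. Hence $\deg f=1$ and $R=0$, and $f$ is an isomorphism. The converse is \eqref{eq:Iso}.
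\end{proof}

\section{Theta functions}\label{sec:Theta}

This section constructs the forms in Theorem~\ref{thm:Theta} and proves Parts~1 and~2. They are the forms of Kazhdan \cite{Kazhdan} and Borel--Wallach \cite[Ch.~VIII]{BW}, written so that their relations are visible. See \cite{Tata} for Heisenberg groups.

Let $(A,\omega)$ be a symplectic space over $\bbQ$. A complex structure $J$ on $A_\bbR$ is \emph{positive} if $H(x,x')=\omega(Jx,x')+i\omega(x,x')$ is a positive definite hermitian form. For $v\in A$ and an entire function $\ph$ on $(A_\bbR,J)$, put
\[
(\rho(v)\ph)(x)=e^{-\pi H(x,v)-\frac\pi2H(v,v)}\ph(x+v).
\]
Let $\calH(A,J)$ be the space of entire functions fixed by $\rho(\Lam)$ for some lattice $\Lam\subset A$. For small $\Lam$, the fixed space $\calH^\Lam$ is the space of sections of an ample line bundle on $A_\bbR/\Lam$. Lattices are identified with their closures in $A\otimes\bbA_f$. The action extends to $A\otimes\bbA_f$ with
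\[
\rho(v)\rho(v')=\psi\big(\tfrac12\omega(v,v')\big)\rho(v+v'),
\]
where $\psi$ is the character $e^{-2\pi ix}$ of $\bbA_f/\wh\bbZ=\bbQ/\bbZ$. By the Stone--von Neumann theorem this is the unique irreducible smooth representation with this multiplication law. It has an invariant inner product, and $\calH(A\oplus A')=\calH(A)\otimes\calH(A')$.

For a locally constant function $\Psi$ of compact support on $A\otimes\bbA_f$, the operator $\rho(\Psi)$ has finite rank, and these operators exhaust $\calH\otimes\ol\calH$. The \emph{Wigner distribution} of $\mu\in\calH^*$ is
\[
\nu_\mu(\Psi)=(\mu\otimes\ol\mu)(\rho(\Psi)).
\]
It determines $\mu$ up to a scalar and is multiplicative under tensor products. If $\mu\ne0$, then $\nu_\mu(\Lam)>0$ for small $\Lam$. The operator $\ph(x)\mapsto\ph(-x)$ is a multiple of $\int\rho(v)\,dv$. Consequently, if $\mu$ is even, then $\nu_\mu$ is real and \emph{self-dual}: it is a multiple of its Fourier transform with respect to $\psi(\frac12\omega)$.

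The reproducing kernel of $\calH^\Lam$ is the sum over $\Lam$ of the translates of $e^{\pi H(x,x')}$. Up to positive constants, evaluation $\ev_0$ at the origin and the derivative $\ev_0\partial_t$ in a direction $t\in A_\bbR$ therefore have Wigner distributions
\begin{equation}\label{eq:Wigner}
\sum_{v\in A}e^{-\frac\pi2H(v,v)}\delta_v
\qquad\text{and}\qquad
\sum_{v\in A}\big(H(t,t)-\pi|H(v,t)|^2\big)e^{-\frac\pi2H(v,v)}\delta_v .
\end{equation}

Now fix $\delta$ and $\Phi$ as in Theorem~\ref{thm:Theta}. Write $a\gg0$ when $a\in F$ is totally positive. A \emph{definite space} is a totally positive definite hermitian space $W$ over $E$, and $|w|^2\in F$ denotes the value of its form on $w$. Definite spaces are classified by dimension and discriminant. For $y=(V',\ell)\in\bbS_\sig$ with $\sig\in\Phi$, let $J_y$ be the complex structure on $V'_\bbR=\bigoplus_{\varsigma\in\Phi}V'\otimes_\varsigma\bbC$ that is $-i$ on $\ell$ and $i$ on its orthogonal complement. Give $V'\otimes_EW$ the symplectic form $\mathrm{Tr}_{E/\bbQ}(\ol\delta\,h\otimes h_W)$, and put
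\[
\calH^y_W=\calH(V'\otimes_EW,\,J_y\otimes1).
\]
These spaces are functorial for isometries of $W$ and take orthogonal sums to tensor products. Write $\calH_a^y$ when $W=E$ with $|1|^2=a$. Fix a base point $o\in B$, omit it from the notation, and set $\calH=\calH_1$. By uniqueness, $\U(\bbV)$ acts projectively on $\calH$, and there is an intertwiner $I:\calH\to\calH_1^y$, unique up to a scalar.

Choose linear coordinates $\xi_1,\dots,\xi_n$ on $\ell^\perp\subset V'\otimes_\sig\bbC$ and $\eta$ on $\ell$, holomorphic for $J_y$ and orthonormal for the form $H$ with $a=1$. They give coordinates $z$ on the leaf, centered at $y$. For $\ph\in\calH_a^y$ define
\begin{equation}\label{eq:Alpha}
\al_\ph=\sum_j\Big(\exp\Big(\frac1{\pi\sig(a)}\sum_kz_k\partial_{\xi_k}\partial_\eta\Big)\partial_{\xi_j}\ph\Big)(0)\,dz_j .
\end{equation}
This form is closed, and it converges for $|z|<1$ by Cauchy's estimates, since $|\ph(x)|e^{-\frac\pi2H(x,x)}$ is bounded.

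\begin{proof}[Proof of Parts 1 and 2 of Theorem~\ref{thm:Theta}]
The map $\ph\mapsto\al_\ph$ is equivariant for the Weil representation of $\SU(V'_\bbR)$. To check this, rescale so that $a=1$. The compact factors act by substitution in the remaining variables. An element $k=\mathrm{diag}(k_0,d)$ of $\mathrm S(\U(n)\times\U(1))$ acts by $\ph\mapsto d\cdot\ph\circ k^{-1}$, which corresponds to $z\mapsto k_0z/d$. The rest of the complexified Lie algebra is spanned by $\pi^{-1}\partial_{\xi_j}\partial_\eta$ and $\pi\xi_j\eta$, and \eqref{eq:Alpha} turns these into the Lie derivatives along $\partial_{z_j}$ and $z_j\sum_kz_k\partial_{z_k}$.

Each $\ph$ is fixed by a congruence subgroup of $\SU(V')$, by the transformation law for theta functions \cite{Kazhdan,BW}. So $\al_\ph\in\Omega(B')$. The center of $\U(V'_\bbR)$ only rescales the forms, so the map is projectively equivariant for $\U(V')$, and hence for $\ol\Gam$. Composing with $I$ gives the map in Theorem~\ref{thm:Theta}. By equivariance, at every point $y=(V',\ell)$,
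\begin{equation}\label{eq:Ty}
T_y=\{\ev_0\,\partial_t\,I\ :\ t\in\ell^\perp\subset V'\otimes_\sig\bbC\}.
\end{equation}
This gives $T_{gy}=gT_y$. By \eqref{eq:Wigner}, a nonzero element of $T_y$ determines $V'$ as the span of the atoms of its Wigner distribution, and determines $H$ by the decay of their masses. Thus it determines $y$. Finally, $\calH_1^y$ realizes all jets at $0$, because pulling back an ample line bundle by multiplication by a large integer makes it separate jets. With \eqref{eq:Alpha}, this proves Part~1.

The $\al_\ph$ are the holomorphic theta lifts from the unitary group of the skew-hermitian line defined by $\delta$. Part~2 is thus the theorem that $H^{1,0}$ of a congruence ball quotient of simplest type is spanned by theta lifts when $n\ge2$; see \cite[Cor.~7.3]{BMM} and \cite[Prop.~4.13]{Liu}.
\end{proof}

To describe the relations, put $\bbH=\bigoplus_{a\gg0}\calH_a$. A nonzero vector $w$ in a definite space identifies $\calH_{Ew}$ with $\calH_{|w|^2}$ through $x\mapsto x\otimes w$. Thus $\mu\in\bbH^*$ defines functionals $\mu(w)\in\calH_{Ew}^*$. Say that $\mu$ has \emph{weight} $\chi$ if $\mu(ew)=\chi(e)\mu(w)$ for all $e\in E^\times$. Two functionals $\mu_1,\mu_2$ of weight $\tau$ \emph{commute} if, for orthogonal bases $w_1,w_2$ of any definite plane $U$, the element
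\begin{equation}\label{eq:Commute}
\mu_1(w_1)\otimes\mu_2(w_2)-\mu_2(w_1)\otimes\mu_1(w_2)\in\calH_U^*
\end{equation}
depends only on $w_1\wedge w_2$.

\begin{lem}\label{lem:Relations}
If $\beta:\Omega(B)\to Z^*$ preserves relations, then the functionals $\ph\mapsto\beta(\al_\ph)(v)$ on $\bbH$, for $v\in Z$, have weight $\tau$ and commute with one another.
\end{lem}

\begin{proof}
Both assertions express linear relations among the $\al_\ph$ or their wedge products, so it suffices to check them on $B$. The derivative $\partial_{\xi_j}^w$ along $V\otimes w$ is $\tau$-linear in $w$, and $\partial_\eta^w$ is $\ol\tau$-linear. The operator $\tau(|w|^2)^{-1}\partial_{\xi_k}^w\partial_\eta^w$ therefore depends only on $Ew$, which gives the weight. Its sum over an orthogonal basis of $U$ is independent of the basis. By \eqref{eq:Alpha}, it remains to note that $\partial_{\xi_j}^{w_1}\partial_{\xi_k}^{w_2}-\partial_{\xi_k}^{w_1}\partial_{\xi_j}^{w_2}$ depends only on $w_1\wedge w_2$.
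\end{proof}

\section{Gaussian functionals}\label{sec:Gauss}

Call a nonzero $\kappa\in\bbH^*$ \emph{Gaussian} if $\kappa(w_1)\otimes\kappa(w_2)$ depends only on $w_1\wedge w_2$, for orthogonal bases of any definite plane. This condition is a form of Riemann's theta relations. The result of this section is an adelic and hermitian counterpart to Mumford's theorem that solutions of those relations come from abelian varieties \cite{Mumford}. The proof is different, and is closer to the Kac--Bernstein characterization of the normal distribution.

\begin{prop}\label{prop:Gauss}
Suppose $\kappa$ is Gaussian of weight $\tau\varsigma$ for an embedding $\varsigma:E\to\bbC$. Then $\ol\varsigma\in\Phi$, and there are $y\in\bbS_{\ol\varsigma}$ and intertwining isomorphisms $I_a:\calH_a\to\calH_a^y$ with $\kappa|_{\calH_a}=\ev_0I_a$ for all $a$.
\end{prop}

\begin{proof}
The restrictions $\kappa_a=\kappa|_{\calH_a}$ are even. They are all nonzero, since the planes $\langle a,a\rangle$ are isometric to one another. Let $\nu_a$ be their Wigner distributions on $\bbV$. Compare an orthogonal basis $w_1,w_2$ having norms $a,b$ with the basis $w_1+w_2$, $(bw_1-aw_2)/(a+b)$. Up to positive constants, denoted $c$ below, this and the weight show that
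\begin{align}
(x,x')\mapsto\Big(\frac{ax+bx'}{a+b},\,x-x'\Big)\ &\text{ carries }\nu_a\otimes\nu_b\text{ to }\nu_{a+b}\otimes\nu_{ab/(a+b)},\label{eq:A}\\
x\mapsto ex\ &\text{ carries }\nu_{ae\ol e}\text{ to }\nu_a\quad(e\in E^\times).\label{eq:B}
\end{align}

\emph{Step 1: positivity and support.} For a compact open set $O$ and sufficiently small $\Lam$, \eqref{eq:A} with $a=b$ gives
\begin{equation}\label{eq:Square}
\sum_{x\in O/\Lam}\nu_a(x+\Lam)^2=c\,\nu_{2a}(O)\,\nu_{a/2}(\Lam).
\end{equation}
The $\nu_a$ are real, so they are all positive measures. Their supports $\Sigma_a$ contain $0$. Taking $x=x'$ in \eqref{eq:A} gives $\Sigma_{a+b}=\Sigma_a\cap\Sigma_b$. Since $ka-b\gg0$ for large integers $k$, the support $\Sigma$ is independent of $a$. By \eqref{eq:A} and \eqref{eq:B}, it is a closed $E$-subspace.

Put $C=\Sigma^\perp$. For $v\in C$, the functionals $\kappa_a\rho(v)$ and $\kappa_a$ have the same Wigner distribution. So $\kappa_a$ is an eigenvector for $\rho(C)$, and $C$ is isotropic. The eigencharacter is trivial, as $\kappa_a$ is even and $C$ is divisible. Choose a Witt decomposition $\bbV=(C\oplus C')\perp\bbV_0$ into $E$-subspaces, prime by prime and integral at almost all primes. In the corresponding mixed model,
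\begin{equation}\label{eq:Mixed}
\calH_a=C_c^\infty(C')\otimes\calH_a(\bbV_0),\qquad\kappa_a=\ev_0\otimes\kappa_a^0.
\end{equation}
Replace $\nu_a$ by the Wigner distribution of $\kappa_a^0$ on $\bbV_0$. These measures are self-dual, satisfy \eqref{eq:A}--\eqref{eq:Square}, and have full support.

\smallskip
\emph{Step 2: there is an atom at $0$.} Fix a compact open subgroup $\Lam\subset\bbV_0$, and put $\phi_a(x)=\nu_a(x+\Lam)/\nu_a(\Lam)$. By self-duality, $\phi_a$ is the Fourier transform of a probability measure whose support is the whole annihilator of $\Lam$. Hence $0\le\phi_a(x)<1$ for $x\notin\Lam$. Let $v(x)$ be the vector with entries $\phi_{2a}(x+\eta)$ for $\eta\in\frac12\Lam/\Lam$. By \eqref{eq:A} and \eqref{eq:B},
\[
\phi_a(x+x')\phi_a(x-x')=\langle v(x),v(x')\rangle/\langle v(0),v(0)\rangle .
\]
As in Regev and Stephens-Davidowitz \cite{RSD}, the inequality $2\langle v,v'\rangle\le|v|^2+|v'|^2$ now gives $2\phi_a(x)\phi_a(x')\le\phi_a(x+x')+\phi_a(x-x')$. Applied to $2a$ and $x'=\eta$, this says that $v(x)\ge\phi_{2a}(x)v(0)$ entry by entry. Taking $x'=0$ in the displayed identity yields $\phi_{2a}\le\phi_a^2$.

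For a positive integer $k$, \eqref{eq:B} gives
\[
\varrho(a,k):=\frac{\nu_a(\Lam)}{\nu_a(k\Lam)}=\sum_{x\in k^{-1}\Lam/\Lam}\phi_{ak^2}(x),\qquad\varrho(a,kk')=\varrho(a,k)\varrho(ak^2,k').
\]
For fixed $k$, the numbers $\varrho(4^ja,k)$ thus tend to $1$ doubly exponentially in $j$. So $\varrho(a,2^j)=\prod_{i<j}\varrho(4^ia,2)$ is bounded. Letting $j\to\infty$ in
\[
\varrho(a,k)\le\varrho(a,2^jk)=\varrho(a,2^j)\varrho(4^ja,k)
\]
bounds $\varrho(a,k)$ independently of $k$. Therefore $\nu_a\{0\}>0$.

\smallskip
\emph{Step 3: the rational structure.} Shrinking $\Lam$ in \eqref{eq:Square} gives
\[
\sum_{x\in O}\nu_a\{x\}^2=c\,\nu_{2a}(O)\,\nu_{a/2}\{0\},
\]
so all the measures are purely atomic. The argument used for supports shows that the set $V'$ of atoms is an $E$-subspace independent of $a$. Write $\nu_a\{x\}=\nu_a\{0\}e^{-Q_a(x)}$ on $V'$, so $Q_a\ge0$. By \eqref{eq:A} and \eqref{eq:B}, one has $Q_{a+b}=Q_a+Q_b$ and $Q_{ae\ol e}(x)=Q_a(ex)$, and $Q_a$ satisfies the parallelogram law. Thus it is a quadratic form over $\bbQ$.

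Let $V''\subseteq V'$ be a $\bbQ$-subspace of finite dimension. Since $\nu_a(\Lam)$ is finite, each sublevel set of $Q_a$ on $V''\cap\Lam$ is finite. Hence $Q_a$ is positive definite on $V''_\bbR$ and $V''\cap\Lam$ is a lattice. For each prime $p$, its reduction modulo $p$ injects into $\Lam/p\Lam$. It follows that $V'$ has finite dimension and that $V'\otimes\bbA_f\to\bbV_0$ is a closed embedding. It is onto because $V'$ is dense.

Let $\omega_a$ be the symplectic form for $\calH_a$. By Poisson summation, the Fourier transform of $\nu_a$ is the analogous measure on $\{x:\omega_a(x,V')\subseteq\bbQ\}$ built from the dual quadratic form. Self-duality therefore says that $\omega_a$ is rational on $V'$, so that $h$ takes values in $E$, and that $Q_a(x)=\frac\pi2\omega_a(Jx,x)$ for a positive complex structure $J$. Since $Q_a$ is invariant under $E^1$, which generates $E$, the structure $J$ is $E$-linear. It is the same for all $a$ that are norms, hence for all $a$ by additivity. By \eqref{eq:Wigner}, $\kappa_a^0$ is evaluation at $0$ on the theta functions of $(V',\omega_a,J)$.

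\smallskip
\emph{Step 4: the signature.} For $u\in E^1\smallsetminus\{1\}$, let $R(u)\ph=\ph\circ u$ on $\calH_1$. Let $R'(u)$ be the operator given by composition with $u$ on both factors of \eqref{eq:Mixed}, using the model from Step~3. Both induce the same automorphism of the Heisenberg group, and $R'(u)$ fixes $\kappa_1$. Thus $R(u)=\tau\varsigma(u)R'(u)$.

Take traces against the projection onto $\calH_1^\Lam$ for small $\Lam$. Apply the holomorphic Lefschetz formula to the correspondence defined by $u$ on $V_\bbR/\Lam$. A fixed point $x\in(1-u)^{-1}\Lam$ contributes $e^{\pi i\omega_1(x,ux)}/\det_{J_o}(1-u)$, and the numerator is $1$ for small $\Lam$. So the trace of $R(u)$ is a positive multiple of $1/\det_{J_o}(1-u)$. Likewise the trace of $R'(u)$ is a positive multiple of $1/\det_J(1-u)$, since the factor $C_c^\infty(C')$ contributes the integral of a nonnegative kernel that is positive near $0$. Divide the resulting identity by its complex conjugate and use $(1-z)/(1-\ol z)=-z$ for $|z|=1$. This gives
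\[
\det\nolimits_J(-u)=\tau\varsigma(u)^2\det\nolimits_{J_o}(-u).
\]
If $V'$ has signature $(p_\sig,q_\sig)$ at $\sig\in\Phi$, it follows that
\[
\prod_{\sig\in\Phi}\sig(u)^{p_\sig-q_\sig}=\varsigma(u)^2\prod_{\sig\in\Phi}\sig(u)^{n+1}\qquad(u\in E^1).
\]
The exponents can be compared because $E^1$ is dense in $\U(1)^\Phi$. Since $p_\sig+q_\sig=\dim_EV'\le n+1$, one must have $\ol\varsigma\in\Phi$. Since $F\ne\bbQ$, there is another $\sig\in\Phi$, and there $p_\sig=n+1$. Hence $C=0$, and $V'$ is a rational structure with signature $(n,1)$ at $\ol\varsigma$ and positive definite elsewhere. So $J=J_y$ for some $y\in\bbS_{\ol\varsigma}$.
\end{proof}

\section{Commuting functionals}\label{sec:Pairs}

This section extracts a Gaussian functional from a commuting pair. Fix commuting $\mu_1,\mu_2\in\bbH^*$ whose restrictions to $\calH_1$ are linearly independent. Applying \eqref{eq:Commute} to $\langle a,a\rangle\cong\langle1,1\rangle$ shows that they are independent on every $\calH_a$. Let $Z$ be their span, and write
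\[
Z\otimes Z=\bbC\epsilon\oplus S,\qquad\epsilon=\mu_1\otimes\mu_2-\mu_2\otimes\mu_1,\qquad S=\Sym^2Z.
\]

A \emph{frame} in a definite space $W$ is an ordered orthogonal decomposition into lines $L_1,\dots,L_k$. Fix a generator $\mathrm{vol}_W$ of $\bigwedge^kW$; on orthogonal sums the product of the generators is understood. Choose $w_i\in L_i$ with $w_1\wedge\dots\wedge w_k=\mathrm{vol}_W$. Evaluating the $i$th factor at $w_i$ defines an injection
\[
[L_1,\dots,L_k]:Z^{\otimes k}\longrightarrow\calH_W^*
\]
that does not depend on the $w_i$. Permuting the lines and the tensor factors together multiplies it by the sign of the permutation. Let $\gamma\in\U(W)$ act on $\calH_W^*$ by transport of structure times $\tau(\det\gamma)^{-1}$, so that $\gamma[L_1,\dots,L_k]=[\gamma L_1,\dots,\gamma L_k]$. Let $r_L$ be the reflection that is $-1$ on the line $L$, and let $p_L=\frac12(1+r_L)$, acting on $\calH_W^*$.

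In a plane $U$, the hypothesis says that $u_U=[L,L^\perp](\epsilon)$ is independent of $L$. Put $g_L=[L,L^\perp]|_S$, so $g_{L^\perp}=-g_L$. The first goal is to show that $g_L$ depends linearly on the orthogonal projection to $L$, in analogy with Gleason's theorem on frame functions \cite{Gleason}.

In a space of dimension four, $R(P)=[L_1,L_2,L_3,L_4](\epsilon\otimes\epsilon)$ depends only on the plane $P=L_1+L_2$. With subscripts indicating tensor factors, the Pl\"ucker relation $\epsilon_{12}\epsilon_{34}+\epsilon_{13}\epsilon_{42}+\epsilon_{14}\epsilon_{23}=0$ gives
\begin{equation}\label{eq:Plucker}
R(L_1+L_2)+R(L_1+L_3)+R(L_1+L_4)=0.
\end{equation}
The tensor $b=\frac12\epsilon_{12}\epsilon_{34}-\epsilon_{13}\epsilon_{24}$ lies in $S\otimes S$ and is symmetric and nondegenerate. It defines a bilinear form $\langle\,,\rangle$ on $S^*$ and an adjoint $c\mapsto c^*$ on $\End(S)$. For lines $L\subset U$ and $L'\subset U'$ in orthogonal planes,
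\begin{equation}\label{eq:Rg}
R(L+L')=-\tfrac12u_U\otimes u_{U'}+(g_L\otimes g_{L'})(b).
\end{equation}

\begin{lem}\label{lem:Cosine}
For lines $L,L'$ in a definite plane $U$, there is $c(L,L')\in\End(S)$ with $p_Lg_{L'}=g_L\,c(L,L')$. Moreover $c(L',L)=c(L,L')^*$.
\end{lem}

\begin{proof}
This is clear if $L'$ is $L$ or $L^\perp$. Otherwise $L'$ is spanned by $w_1+w_2$ with nonzero $w_1\in L$ and $w_2\in L^\perp$. Identify $Fw_1+Fw_2$ with the field $F'=F(j)$, where $w_1=1$, $w_2=j$, and $j^2=-|w_2|^2/|w_1|^2$. Let $x\mapsto x^\dagger$ be the conjugation of $F'/F$. Then $U=F'\otimes_FE$, with $|x|^2=|w_1|^2xx^\dagger$ for $x\in F'$. Let $U_0$ be the same space with $|x|^2=2xx^\dagger$. The map $x\otimes x'\mapsto(xx',xx'^\dagger)$ extends to an isometry $U\otimes_EU_0\to U\oplus U$.

Apply \eqref{eq:Plucker} to the frame spanned by $x\otimes x'$, $x\otimes jx'$, $jx\otimes x'$, $jx\otimes jx'$. The first plane depends only on $x$ and the second only on $x'$. The third is spanned by $(xx',0)$ and $(0,x/x')$. Put $G(x,x')=(g_{Ex}\otimes g_{Ex'})(b)$. By \eqref{eq:Rg}, $G(xx',x/x')$ is the sum of a function of $x$ and a function of $x'$. With $v=1+j$, take $x\in\{1,v\}$ and $x'\in\{1,v^{-1}\}$ to obtain
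\[
G(v^{-1},v)+G(v,v)=G(1,1)+G(1,v^2).
\]
The vectors $1,v,v^{-1},v^2$ span $L,L',r_LL',r_{L'}L$, so this reads
\[
(p_Lg_{L'}\otimes g_{L'})(b)=(g_L\otimes p_{L'}g_L)(b).
\]
Both assertions follow, since $g_L$ and $g_{L'}$ are injective and $b$ is nondegenerate.
\end{proof}

Suppose $L'$ is spanned by $w$ with $|w|^2=a$, and the projection of $w$ to $L$ has norm $ax$. Then $c(L,L')$ depends only on $a$ and $t=2x-1$; denote it by $c_a(t)$. This is defined for all $a\gg0$ and $-1\ll t\ll1$, and $c_a(\pm1)=\pm1$. One has
\begin{equation}\label{eq:cRules}
c_a(-t)=-c_a(t),\qquad c_{ae\ol e}=c_a,\qquad c_a(t)^*=c_{ax}(t).
\end{equation}

\begin{lem}\label{lem:Scalar}
There is $\sig\in\Phi$ such that $c_a(t)$ is the scalar $\sig(t)$ for all $a$ and $t$.
\end{lem}

\begin{proof}
\emph{Step 1: the trace is linear.} Let $C_a(t)=1\oplus c_a(t)$ on $\bbC\epsilon\oplus S$, so that $p_L[L',L'^\perp]=[L,L^\perp]C_a(t)$. Let $\iota_1:Z\to Z^{\otimes3}$ be $\mu\mapsto\mu\otimes\epsilon$, and let $\iota_1^*$ be its left inverse that kills $Z\otimes S$. Define $\iota_k,\iota_k^*$ by cyclic permutation. Then $\iota_1^*+\iota_2^*+\iota_3^*=0$.

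Given $x_1,x_2,x_3\gg0$ with sum $1$, take an orthogonal basis $w_1,w_2,w_3$ with $|w_k|^2=ax_k$, and put $L_k=Ew_k$ and $w=w_1+w_2+w_3$. The map $[Ew,M,M']\iota_1$ does not depend on the lines $M,M'$ completing the frame. Take $M\subset L_1+L_2$, and apply $p_{L_3}$ and then $p_{L_2}$. The result is $[L_1,L_2,L_3]\Xi$, where
\begin{equation}\label{eq:Xi}
\Xi=C_{a(x_1+x_2)}\Big(\frac{x_1-x_2}{x_1+x_2}\Big)_{12}\;C_a(1-2x_3)_{13}\;\iota_1 .
\end{equation}
Scalars act trivially on frames, so here $p_{L_2}p_{L_3}=\frac14(1+r_{L_1}+r_{L_2}+r_{L_3})$. Thus $\Xi$ also equals the two cyclic permutations of \eqref{eq:Xi}. The first factor in \eqref{eq:Xi} is absorbed by $\iota_3^*$. Hence $\iota_k^*\Xi=A(1-2x_k)$ for each $k$, where $A(t)=\iota_3^*C_a(t)_{13}\iota_1$ is $-\frac12$ times the partial trace of $(-1)\oplus c_a(t)$. Summing over $k$ gives
\[
A(1-2x_1)+A(1-2x_2)+A(1-2x_3)=0 .
\]
So $A$ satisfies Jensen's equation, and it is affine over $\bbQ$.

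The partial trace determines the trace and the skew-adjoint part of an endomorphism of $S$, as these are the first two components in $\End(S)=\bbC\oplus\mathfrak{sl}(Z)\oplus\Sym^4Z$. Since $c_a$ is odd, its trace and skew-adjoint part are $\bbQ$-linear in $t$. By \eqref{eq:cRules} the latter vanishes whenever $x$ is a square, so it vanishes identically. Thus $c(L,L')=c(L',L)$. Write the trace as $\theta_a(t)=\sum_{\sig\in\Phi}m_\sig\sig(t)$ with $m_\sig\in\bbC$. Then $A(t)$ is the scalar $\frac14(1-\theta_a(t))$, and $A(1/3)=0$ gives $\sum m_\sig=3$.

\smallskip
\emph{Step 2: the eigenvalues.} In the notation of Lemma~\ref{lem:Cosine}, let $N_k=Ev^k$ and $c=c(L,L')$. The reflection in $N_k$ exchanges $N_{k-1}$ and $N_{k+1}$, so $c(N_k,N_{k\pm1})=c$ for all $k$, and
\[
g_{N_{k+1}}+g_{N_{k-1}}=2g_{N_k}c .
\]
Applying $p_L$ gives $c_a(\sfT_k(t))=\sfT_k(c_a(t))$ for the Chebyshev polynomials $\sfT_k$. Therefore $\tr P(c_a(t))=\sum m_\sig P(\sig(t))$ for every polynomial $P$. Taking $t$ that generates $F$ shows that the $m_\sig$ are nonnegative integers. For all $t$, the eigenvalues of $c_a(t)$ are then the $\sig(t)$ with multiplicities $m_\sig$.

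Now take $x_2=x_3=x\ne1/3$. Since $c_{a'}(0)=0$ for all $a'$, a cyclic permutation of \eqref{eq:Xi} shows that $\Xi=\iota_1A(4x-1)=(1-\theta_a(x))\iota_1$. Substitute this in \eqref{eq:Xi}, invert the first factor, apply $\iota_1^*$, and take traces. The result is
\[
4-2\theta_a(x)=\big(1-\theta_a(x)\big)\Big(1+\sum_\sig m'_\sig\frac{1-\sig(x)}{1-3\sig(x)}\Big),
\]
where $(m'_\sig)$ are the multiplicities for $a(1-x)$. There are finitely many possibilities for $(m'_\sig)$, so one occurs for a set of $x$ that is Zariski dense in $F\otimes\bbC$. For that choice the identity holds in independent variables $\sig(x)$. If $m'_\sig>0$, the pole along $\sig(x)=1/3$ must cancel, which forces $\theta_a=3\sig$. This $\sig$ is the same for $a$ and $ax$ whenever $0\ll x\ll1$ generates $F$, by \eqref{eq:cRules}. So it is independent of $a$.

\smallskip
\emph{Step 3: semisimplicity.} It remains to show that $c$ is semisimple when $t\ne0$. Let $\gamma=r_Lr_{L'}\in\SU(U)$, so $(\gamma+\gamma^{-1})g_L=2g_L(2c^2-1)$. Since $c$ is invertible, it suffices to show that $\gamma$ acts semisimply on a space of finite dimension containing $g_L(S)$. This is clear if $\gamma$ has finite order.

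Otherwise, invert enough primes to put $\gamma$ in an arithmetic subgroup $G$ of $\SU(U)$, over a ring of $\Sigma$-integers of $F$, whose rank over $\Sigma$ is at least two. Such a group is finitely generated. By theorems of Margulis \cite[Ch.~VIII, Thms.~A and~B]{Margulis}, its infinite normal subgroups have finite index, and any complex representation of finite dimension of a subgroup of finite index is the product of an algebraic representation of $\mathrm{Res}_{F/\bbQ}\SU(U)$ and a commuting representation with finite image. In particular $\gamma$ is semisimple in any such representation.

Let $\mathcal M$ be the span of the $g_N(S)$ over all lines $N\subset U$. By Lemma~\ref{lem:Cosine}, each $r_N+1$ has finite rank on $\mathcal M$, and hence so does $\gamma-1$. The elements $\gamma'\in G$ for which $\gamma'-1$ has finite rank form an infinite normal subgroup $G'$, which is thus of finite index and finitely generated. So $g_L(S)+\sum_{\gamma'\in G'}(\gamma'-1)\mathcal M$ is a representation of $G'$ of finite dimension, as needed.
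\end{proof}

From now on, \emph{sesquilinear} means $\sig$-linear in the first variable and $\ol\sig$-linear in the second.

\begin{lem}\label{lem:Sesqui}
On definite spaces $W$ of dimensions $2$, $3$, and $4$, respectively, there are sesquilinear maps $\sfB$ on $W$, $W$, and $\bigwedge^2W$ with
\begin{align*}
\sfB(w,w)&=\sig(|w|^2)\,g_{Ew},\\
\sfB(w,w)&=\sig(|w|^2)\,[Ew,M,M']\iota_1,\\
\sfB(w\wedge w',w\wedge w')&=\sig(|w\wedge w'|^2)\,R(Ew+Ew').
\end{align*}
\end{lem}

\begin{proof}
Start with dimension three, and let $q(w)$ be the right side, with $q(0)=0$. Lemma~\ref{lem:Scalar} says that $p_L[L',L'^\perp]=\sig(x)[L,L^\perp]+\sig(1-x)[L^\perp,L]$. Hence
\[
q(v+w)+q(v-w)=2q(v)+2q(w)\qquad(v\perp w).
\]
Fix $v\ne0$, and put $d(w)=q(v+w)-q(v)-q(w)$ on $v^\perp$. Then $d$ is odd, and $d(w+w')+d(w-w')=2d(w)$ for $w\perp w'$. Exchanging $w$ and $w'$ shows that $d$ is additive on orthogonal pairs.

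An argument of R\"atz \cite{Ratz} removes the orthogonality. Given nonzero $w\perp w'$ and $e\in E$, choose $e'$ with $ew-e'w'\perp w+w'$. Then
\[
d((1+e)w)+d((1-e')w')=d(w)+d(w')+d(ew)-d(e'w').
\]
Adding the same identity for $-w'$ gives $d((1+e)w)=d(w)+d(ew)$. So $d$ is additive. By the symmetry between $v$ and $w$, the map $q$ is quadratic over $\bbQ$ on each plane, and hence on $W$. Since $q(ew)=\sig(e\ol e)q(w)$, it is the diagonal of a sesquilinear map.

Dimension two follows by restricting $q$ to a plane and contracting the remaining tensor factor. In dimension four, fix $w$. The right side is then a fixed linear function of $q(w'')$, where $w''$ is the projection of $w'$ to $w^\perp$. By symmetry it is the diagonal of a sesquilinear map in each of $w$ and $w'$. It is unchanged by $w\mapsto w+ew'$, so its polarization is alternating in the two linear variables and in the two antilinear variables.
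\end{proof}

\begin{prop}\label{prop:Pairs}
There is $y\in\bbS_\sig$ such that $Z|_{\calH_1}\subseteq T_y$.
\end{prop}

\begin{proof}
\emph{Step 1: a bilinear map.} Let $w_1,w_2$ be an orthogonal basis of a plane $U$, with $\mathrm{vol}_U=w_1\wedge w_2$. The maps $\sfB(w_1,w_2):S\to\calH_U^*$, for all values of the two norms, define a bilinear map
\[
\zeta:\bbH\times\bbH\longrightarrow S^*
\]
of weight $\tau\sig$ in the first variable and $\tau\ol\sig$ in the second. Its values on each $\calH_a\times\calH_{a'}$ span $S^*$. Indeed, for nonzero $s\in S$, the map $\sfB(\cdot,\cdot)(s)$ is nonzero and $\SU(U)$-equivariant. Since $g_L+g_{L^\perp}=0$, it factors through the irreducible adjoint representation, so $\sfB(w_1,w_2)(s)\ne0$.

Take an orthogonal basis $w_1,\dots,w_4$ of a space $W$, with $\mathrm{vol}_W=w_1\wedge w_3\wedge w_2\wedge w_4$. Apply \eqref{eq:Rg} to the lines through $w_1+ew_3$ and $w_2+e'w_4$, and compare coefficients of $\ol\sig(ee')$ using Lemma~\ref{lem:Sesqui}. This shows that $\sfB(w_1\wedge w_2,w_3\wedge w_4)$ is the functional
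\begin{equation}\label{eq:Four}
\ph_1\otimes\ph_2\otimes\ph_3\otimes\ph_4\longmapsto\langle\zeta(\ph_1,\ph_3),\zeta(\ph_2,\ph_4)\rangle .
\end{equation}
As an element of $\calH_W^*$, it therefore depends only on $w_1\wedge w_2$ and $w_3\wedge w_4$. The weights are even, so \eqref{eq:Four} is symmetric in $\ph_1,\ph_2$ and in $\ph_3,\ph_4$.

Let $\calQ$ be the span of the symmetric forms in $(\ph_1,\ph_2)$ obtained from \eqref{eq:Four} by fixing $\ph_3,\ph_4$. An element of rank one in $\calQ$ would be the square of a Gaussian functional of weight $\tau\sig$. Since $\ol\sig\notin\Phi$, Proposition~\ref{prop:Gauss} shows that $\calQ$ has no element of rank one.

\smallskip
\emph{Step 2: the Gaussian.} Write $\zeta_\ph=\zeta(\cdot,\ph)$. Choose $\ph_0$ so that $\zeta_0=\zeta_{\ph_0}$ has maximal rank and $\langle\zeta_0\cdot,\zeta_0\cdot\rangle\ne0$; both conditions are generic. This form has rank at least two, so $N=\zeta_0(\bbH)$ is a nondegenerate subspace of $S^*$ of dimension two or three. For any $\ph$, the space $\zeta_\ph(\ker\zeta_0)$ lies in $N$ by maximality of the rank, and in $N^\perp$ by symmetry. So it is zero, and
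\[
\zeta_\ph=(A_\ph+A'_\ph)\zeta_0,\qquad A_\ph:N\to N,\quad A'_\ph:N\to N^\perp,
\]
with $A_\ph$ self-adjoint. Viewed as a space of operators on $N$, $\calQ$ contains $1$, $A_\ph$, and $A_\ph^2+A_\ph'^*A_\ph'$. In either dimension it thus contains $\bbC[A_\ph]$. A nonscalar matrix of size at most three has a polynomial of rank one, so $A_\ph$ is a scalar $\kappa(\ph)$. Then $A_\ph'^*A_\ph'\in\calQ$, which forces $A'_\ph=0$ because $\dim N^\perp\le1$. Therefore $\zeta=\zeta_0\otimes\kappa$. By \eqref{eq:Four}, $\kappa$ is Gaussian of weight $\tau\ol\sig$. Let $y=(V',\ell)\in\bbS_\sig$ and $I_a$ be given by Proposition~\ref{prop:Gauss}.

\smallskip
\emph{Step 3: the Leibniz rule.} Take an orthogonal basis of a space of dimension three, with $w_1\wedge w_2\wedge w_3=\mathrm{vol}$. For $\mu\in Z$, the functional $\sfB(w_1,w_2)(\mu)$ is obtained from the component of $\mu\otimes\epsilon$ in $S\otimes Z$ by applying $\zeta_0(w_1)\otimes\kappa(w_2)$ to the first factor and evaluating the second at $w_3$. It is additive in $w_2\in w_1^\perp$. Contract the factor at $w_1$, using that $\zeta_0$ maps each $\calH_a$ onto $S^*$. It follows that, in every definite plane $U$ and for every $\mu\in Z$, the functional
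\[
\kappa(w_2)\otimes\mu(w_3),\qquad\text{where }w_3\perp w_2\text{ and }w_2\wedge w_3=\mathrm{vol}_U,
\]
is additive in $w_2$.

The maps $I_a$ define intertwiners $I(w):\calH_{Ew}\to\calH_{Ew}^y$, with $I(ew)=\tau\ol\sig(e)I(w)$. By Schur's lemma and the Gaussian property, $I(w_2)\otimes I(w_3)$ depends only on $\mathrm{vol}_U$. Put $D=\sig(a)\,\mu I_a^{-1}$ on $\calH_a^y$. This has weight $\sig$. The vector $w=|w_2|^2w_3$ is an additive bijective function of $w_2$, and $D(w)=\sig(|\mathrm{vol}_U|^2)\,\mu(w_3)I(w_3)^{-1}$. Hence the functional on $\calH_U^y$ that restricts to $V'\otimes w$ and applies $D$ is additive in $w$. Applying this to a sum of two orthogonal vectors gives
\[
D(\ph\ph')=D(\ph)\ph'(0)+\ph(0)D(\ph')\qquad(\ph\in\calH_a^y,\ \ph'\in\calH_{a'}^y).
\]

So $D$ induces a point derivation on the ring of quotients $\ph/\ph'$ with $a=a'$ and $\ph'(0)\ne0$. This ring is the union of the local rings at $0$ of the abelian varieties $V'_\bbR/\Lam$. The derivation is therefore $\ev_0\partial_t$ for a tangent vector $t$, and $D-\ev_0\partial_t$ is a multiple of $\ev_0$ on each $\calH_a^y$. That multiple is zero because $D$ is odd. Finally, $D$ has weight $\sig$, so $E$ acts on $t\in(V'_\bbR,J_y)$ through $\sig$. This means $t\in\ell^\perp\subset V'\otimes_\sig\bbC$, and \eqref{eq:Ty} completes the proof.
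\end{proof}

\begin{proof}[Proof of Part 3 of Theorem~\ref{thm:Theta}]
By Lemma~\ref{lem:Relations} and Proposition~\ref{prop:Pairs}, each plane in $T(\beta)$ lies in some $T_y$. By Part~1, all planes through a fixed nonzero vector give the same $y$. Hence $T(\beta)\subseteq T_y$.
\end{proof}

\end{document}
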